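\documentclass{amsart}
\usepackage{amssymb,stmaryrd}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[Curved gentle algebras and mutation]{Curved Gentle Algebras and Mutation Invariance of Khovanov Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove that the Khovanov homology of a knot, unreduced and with coefficients in any field, is invariant under positive Conway mutation and under every mutation of an algebraic tangle. The same holds for Bar-Natan homology with its module structure. The main tool is a curved deformation of the gentle algebra of the Conway sphere.
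\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A sphere that meets a knot in four points cuts it into two tangles. If one of these is given a half turn and glued back, the result is a mutant of the knot. The Jones polynomial cannot tell mutants apart, and it is a long-standing problem whether Khovanov homology \cite{Kh} can. Wehrli \cite{W1} found mutant links with different homology, but for knots there is invariance in characteristic $2$, by theorems of Bloom \cite{Bl} and Wehrli \cite{W2}. The latter builds on an approach of Bar-Natan \cite{BN2}.

In other characteristics there is a sign problem. Kotelskiy, Watson and Zibrowius \cite{KWZ1} located the signs in the local systems of their immersed curve invariants and deduced that Rasmussen invariants are preserved by mutation. In \cite{KWZ4} they treat reduced Khovanov homology over an arbitrary field. Jaeger \cite{J} proved that reduced $\mathfrak{sl}_N$-homology is invariant under positive mutation when $N$ is odd. As far as we know, the unreduced theory and Bar-Natan homology have remained open outside characteristic $2$. There they cannot be read off from the reduced homology.

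In this paper we solve the problem for both theories, over every field, in two cases. The first is \emph{positive} mutation, the one half turn out of three that respects the orientation of the knot. Here the tangles are arbitrary (theorem \ref{positive}). The second is mutation by any of the three half turns when one of the tangles is \emph{algebraic} (theorem \ref{algebraic}). This covers the usual mutations of pretzel, Montesinos and arborescent knots. We do not settle non-positive mutation between two non-algebraic tangles, and over $\Z$ we only obtain what follows from the result over fields.

The idea comes from the work of Bocklandt and van de Kreeke \cite{BK}. They show that the full turns $\ell_m$ around the marked points generate the center of the gentle algebra of a surface, and that filling in $m$ corresponds to a deformation with curvature $y\ell_m$. The Khovanov complex of a tangle is a complex over such a gentle algebra, and it extends over the deformation that fills in one of the tangle ends. We substitute for $y$ the turns around the other marked points. This kills the curvature, and we show that the resulting family of complexes is gauge trivial.

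The homotopies in this construction are those of Batson and Seed \cite{BS}. The first order term of the gauge transformation is a version of the tautological operator of Gorsky, Hogancamp and Mellit \cite{GHM}, which Sano \cite{S} has studied in Khovanov homology. The gauge transformation restricts the curves that can occur in a tangle invariant. We combine this with the classification results of \cite{KWZ1,KWZ3} to show that a closed curve that occurs on both sides of a Conway sphere in a knot has winding numbers $(w,w,-2w)$. On such a curve positive mutation acts by the sign $(-1)^{2w}$.

Finally we use a torus symmetry of the tangle sum to show that $w=0$ for algebraic tangles, so that all three signs are trivial.

\section{The gentle algebra of a Conway sphere}

Until corollary \ref{allfields}, $k$ is a field of characteristic different from $2$. We assume that it is algebraically closed. This does not affect the main theorems, because the homotopy type of a finitely generated free bigraded complex over $k[H]$ can be read off after extending the field.

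\subsection{Tangles and complexes}

\begin{definition}
A \emph{tangle} lies in a ball and has four ends $1,2,3,4$, placed northwest, northeast, southeast and southwest. Closed components are allowed. Its \emph{connectivity} is the end $j\in\{2,3,4\}$ that is joined to the end $1$. We write $\rho_j$ for the half turn of the ball that exchanges the ends $1$ and $j$ and also exchanges the other two.
\end{definition}

We use Bar-Natan's category of dotted cobordisms \cite{BN} over $k[t]$. A sphere is $0$, a sphere with one dot is $1$, two dots equal $t$, and a neck equals the sum of the two ways of cutting it and putting a dot on one side. A circle can be traded for two shifted copies of the empty diagram, so we only need the two crossingless tangles $P_2$ and $P_4$, indexed by their connectivity.

Let $x_i$ be the dot at the end $i$. Then $x_1+x_3=x_2+x_4$. There are saddles $S:P_2\to P_4$ and $S:P_4\to P_2$ with $S^2=x_1+x_3$, and each $P_j$ has an endomorphism $D=x_1-x_3$. The algebra $B$ of all morphisms is the path algebra on these four arrows modulo $DS=SD=0$, see \cite{KWZ1}. The quantum degrees of $S$ and $D$ are $-1$ and $-2$. The central elements
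\[
\ell_j=x_1-(-1)^jx_j\quad(j=2,3,4),\qquad H=2x_1=\ell_2+\ell_3+\ell_4
\]
satisfy $\ell_i\ell_j=0$ for $i\ne j$. Explicitly, $\ell_2$ is the loop $D$ at $P_4$, $\ell_4$ is the loop $D$ at $P_2$, and $\ell_3=S^2$.

\begin{remark}
In the language of \cite{BK}, $B$ is the gentle algebra of the sphere with marked points $2,3,4$ and two arcs, joining $3$ to $4$ and $3$ to $2$. The element $\ell_j$ is the full turn around $j$. The only face contains the end $1$. We keep it punctured, so there are no higher products.
\end{remark}

Let $\cD$ be the homotopy category of finite complexes of quantum shifts of $P_2$ and $P_4$. It is a Krull--Schmidt category. Every object has a \emph{minimal} representative, unique up to isomorphism, whose differential lies in the ideal generated by the arrows. We write $\hom(Y,Z)$ for the bigraded complex of morphisms, $\Hom^*(Y,Z)$ for its homology and $\dim\Hom^*(Y,Z)$ for the Poincar\'e series in a homological variable $s$ and a quantum variable $q$. We put
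\[
K(Y)=\operatorname{Cone}(H:Y\to Y).
\]
If $Y$ is minimal then $K(Y)$ is minimal and has twice as many generators. Summands are always understood up to a shift of the bigrading.

The cube of resolutions of a tangle $T$ is an object $\br T\in\cD$. Suppose that $T$ is part of a link $L$, and let $T'$ be the reflection of the rest of $L$ in the boundary sphere of $T$. We write $L=(T',T)$. Up to a shift that depends only on the numbers of positive and negative crossings,
\begin{equation}\label{gluing}
C(L)=\hom(\br{T'},\br T)
\end{equation}
is the complex of $L$ for the Frobenius algebra $k[t,x]/(x^2-t)$, see \cite{BN,KWZ1}. It is free over $k[H]$ and its homology is the (reduced) \emph{Bar-Natan homology}. The quotients $C(L)/H$ and $C(L)/H^2$ are the reduced and the unreduced Khovanov complex.

\subsection{Curves and winding numbers}

Let $\Sigma$ be the boundary sphere minus the four ends. The quiver of $B$ embeds in $\Sigma$ as a deformation retract, with the cycle $\ell_j$ going around the end $j$. A closed curve $\gamma$ is therefore a cyclically reduced walk in the quiver. Cut it into maximal pieces $D^n$ and $S^n$, with $n\in\Z\setminus\{0\}$. Given a local system $V$ on $\gamma$, put $V\otimes P_j$ at every cut that lies at the vertex $P_j$, and use the pieces as components of a differential, running backwards if $n<0$. One component is twisted by the monodromy. A \emph{bigrading} of $\gamma$ is a choice of degrees that turns this into an object $(\gamma,V)\in\cD$. We say that this object \emph{lies on} $\gamma$ and has rank $\dim V$. Arcs with endpoints in $\{2,3,4\}$ give objects of rank $1$ in the same way.

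\begin{definition}
The \emph{winding numbers} of a closed curve are defined by $[\gamma]=w_2[\ell_2]+w_3[\ell_3]+w_4[\ell_4]$ in $H_1(\Sigma,\Z)$. If $\gamma$ has a bigrading then the quantum degree forces
\begin{equation}\label{sumzero}
w_2+w_3+w_4=0.
\end{equation}
\end{definition}

Attaching a braid $\beta$ to the ends $2,3,4$ defines an equivalence of $\cD$. It commutes with $K$ and sends $\br T$ to $\br{\beta T}$. The \emph{rational tangles} are those of the form $\beta P_2$.

\begin{definition}
For a rational tangle $Q$, let $\gen Q\subset\cD$ be the thick subcategory generated by the shifts of $\br Q$, and let $Q^\perp$ consist of the $Y$ with $\Hom^*(\br Q,Y)=0$.
\end{definition}

The complexes $\hom(\br Q,Y)$ and $\hom(Y,\br Q)$ are, up to a shift, dual complexes of free $k[t]$-modules. So $Y\in Q^\perp$ also satisfies $\Hom^*(Y,\br Q)=0$.

The following theorem collects the results on curves that we use.

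\begin{theorem}[Kotelskiy--Watson--Zibrowius \cite{KWZ1,KWZ3}, see also \cite{HKK}]\label{known}
\leavevmode
\begin{enumerate}
\item The indecomposable objects of $\cD$ are classified by bigraded arcs and by primitive bigraded closed curves with an indecomposable local system.
\item For indecomposable $Y,Z$ we have $\dim\Hom^*(Y,Z)=\rk Y\cdot\rk Z\cdot p$, where $p$ depends only on the two bigraded curves, unless $Y$ and $Z$ lie on the same closed curve. For $Y=(\gamma,W)$ and $Z=(\gamma,V)$ with the same bigrading there is one additional term, $(1+s)\dim\Hom(W,V)$, where $\Hom(W,V)$ denotes the morphisms of local systems.
\item The equivalence given by a braid moves the underlying curves by the corresponding mapping class of $\Sigma$.
\item For every tangle $T$, every indecomposable summand of $K\br T$ lies on a closed curve. For some rational tangle $Q$ it is either \emph{rational}, meaning that it belongs to $\gen Q$, or \emph{special}, meaning that it belongs to $Q^\perp$ and its curve is null-homologous.
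\end{enumerate}
\end{theorem}

\begin{remark}
Part (4) is a weak form of the main theorem of \cite{KWZ3}. That theorem says that after a braid move the curve is either one of the curves $\mathbf r_n$, whose complexes involve only one of the $P_j$, or one of the curves $\mathbf s_{2n}$. The latter is the commutator of the loops $D$ and $(SDS)^n$ at one vertex, and it is disjoint from the arc of the other vertex.

Part (3) is insensitive to signs, and hence to the field. Indeed, a crossing and the corresponding half twist of $\Sigma$ induce equivalences that agree on $P_2$ and $P_4$. They therefore differ by a graded automorphism of $B$, which can only rescale the arrows.
\end{remark}

The torus $G=(k^\times)^3$ acts on $B$: the element $\theta=(\mu_2,\mu_3,\mu_4)$ multiplies one fixed arrow of the cycle $\ell_j$ by $\mu_j$. This action integrates Euler derivations like those in \cite{BK}. On $\cD$ it fixes arcs up to isomorphism, and it multiplies the monodromy of a closed curve by $\prod_j\mu_j^{w_j}$. The next lemma is a form of the description of mutation in \cite{KWZ1}.

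\begin{lemma}\label{signs}
The half turn $\rho_j$ acts on $\cD$ as an element of $G$, and $\br{\rho_jT}\cong\rho_j\br T$. It multiplies the monodromy of a closed curve by $(-1)^{w_j}$.
\end{lemma}
\begin{proof}
The cube of resolutions of $\rho_jT$ is obtained from that of $T$ by a rotation or a reflection of the plane. This fixes $P_2$, $P_4$ and the saddles, and it permutes the $x_i$. Hence $\rho_2=(-1,1,1)$, $\rho_4=(1,1,-1)$ and $\rho_3=(-1,1,-1)$. For $\rho_3$ use \eqref{sumzero}.
\end{proof}

\subsection{Filling in a puncture}

Below, brackets are graded commutators and $\tau$ is a variable.

\begin{proposition}\label{gauge}
Let $T$ have connectivity $j$ and put $\ell=\ell_j$. The cube $(\br T,d)$ has an odd endomorphism $h$ and an even endomorphism $g$, polynomial in $\tau$ with $g(0)=1$, such that
\[
[d,h]=\ell,\qquad h^2=0,\qquad [d,g]=\tau(H-\ell)\,hg.
\]
\end{proposition}

The first two equations say that $(d+yh)^2=y\ell$, so $\br T$ extends over the curved deformation that fills in the end $j$. For $y=-\tau(H-\ell)$ the curvature vanishes, and the third equation says that $g$ is a gauge equivalence between $d$ and $d+yh$.

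\begin{proof}
At every crossing let $\xi$ be the saddle that runs against the differential. With the Koszul sign rule these maps anticommute and square to zero. Let $x,x'$ be the dots at two opposite ends of the crossing. In both resolutions these ends lie on different arcs of the local picture, so neck cutting gives $[d,\xi]=x+x'$. Because a saddle is connected, $(x-x')\xi=0$.

Walk along the strand from the end $1$ to the end $j$. Number the edges $0,\dots,n$ and the passages through crossings $1,\dots,n$. Then $n\equiv j \bmod 2$. Let $y_i$ be $(-1)^i$ times the dot on the edge $i$, and let $\eta_i$ be $(-1)^{i-1}$ times the map $\xi$ of the passage $i$. We get
\[
[d,\eta_i]=y_{i-1}-y_i,\qquad (y_{i-1}+y_i)\eta_i=0,\qquad y_0-y_n=\ell,\qquad y_0+y_n=H-\ell .
\]
The $y_i$ commute with $d$, and together with the $\eta_i$ they generate a graded commutative algebra. Put $h_i=\eta_1+\dots+\eta_i$ and $h=h_n$. Then $[d,h]=\ell$ and $h^2=0$.

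The even elements $v_i=h_{i-1}\eta_i$ satisfy
\[
[d,v_i]=(y_0-y_{i-1})\eta_i-(y_{i-1}-y_i)h_{i-1}.
\]
It follows that $v_i[d,v_i]=0$ and that
\[
\sum_i[d,v_i]=\sum_i(y_0-y_{i-1}-y_i+y_n)\eta_i=(H-\ell)h .
\]
For $g=\prod_i(1+\tau v_i)$ we therefore find
\[
[d,g]=\tau\sum_i[d,v_i]\prod_{r\ne i}(1+\tau v_r)=\tau\sum_i[d,v_i]\,g=\tau(H-\ell)hg.\qedhere
\]
\end{proof}

\begin{example}
Two vertical strands with a full twist have connectivity $4$ and minimal complex $P_4\xrightarrow{S}P_2\xrightarrow{D}P_2$. On $P_2$ we have $\ell=D$ and $H-\ell=S^2$. One can take for $h$ the identity from the third term to the second, and $g=1+\tau u$, where $u$ is the saddle from the third term to the first.
\end{example}

For the curves $\mathbf r_n$ with $n$ odd, the following relation with connectivity appears in \cite{KWZ2}. We need it for all $n$.

\begin{theorem}\label{connectivity}
If $K\br T$ has a nonzero summand in $\gen Q$, then $T$ and $Q$ have the same connectivity.
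\end{theorem}
\begin{proof}
After a braid move we may assume $Q=P_2$. Suppose that $T$ has connectivity $j\ne2$. Write $\{\ell_3,\ell_4\}=\{\ell,\ell'\}$ with $\ell=\ell_j$. The summand is represented by a nonzero minimal complex $Y$ of free modules over
\[
\End(P_2)=k[\ell,\ell']/(\ell\ell'),
\]
and $H-\ell$ acts on it as $\ell'$.

By proposition \ref{gauge}, the maps $g$ and $f=hg$ satisfy
\[
[d,g]=\tau(H-\ell)f,\qquad [d,f]=\ell g .
\]
They commute with $H$, so they induce maps on $K\br T$ with the same relations. Composing with the inclusion and the projection of the summand, we obtain such maps on $Y$. There $g(0)$ is homotopic to the identity, and hence invertible because $Y$ is minimal.

Write $d=\ell C+\ell'A$ modulo $(\ell,\ell')^2$, with matrices $A,C$ over $k$. Let $g_0,f_0$ be the reductions of $g,f$ modulo $(\ell,\ell')$. The linear terms of the two relations give
\[
[C,g_0]=0,\qquad [A,g_0]=\tau f_0,\qquad Cf_0+f_0C=g_0 .
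\]
For $N=CA+AC$ this implies
\[
[N,g_0]=C[A,g_0]+[A,g_0]C=\tau g_0 .
\]
The matrix $g_0$ is invertible over $k(\tau)$, so $N$ is conjugate to $N+\tau$. This is impossible, because the eigenvalues of $N$ lie in $k$.
\end{proof}

\section{Mutation invariance}

\subsection{Confined curves}

\begin{definition}
An indecomposable object is \emph{confined} if it belongs to $\gen Q$ or to $Q^\perp$ for some rational tangle $Q$.
\end{definition}

Whether $(\gamma,V)$ belongs to $Q^\perp$ does not depend on $V$, by theorem \ref{known}(2). The same is clear for $\gen{P_2}$, which consists of the objects whose minimal complex involves only $P_2$, and it follows for $\gen Q$ by theorem \ref{known}(3). So we can speak of confined curves.

\begin{lemma}\label{orthogonal}
Let $Q$ be a rational tangle of connectivity $j$.
\begin{enumerate}
\item On every object of $Q^\perp$ we have $H\simeq\ell_j$.
\item Let $Z$ be indecomposable with $\ell_j\simeq0$ on $Z$. If $K(Z)$ has a nonzero summand in $Q^\perp$, then $Z\in Q^\perp$ and $H\simeq0$ on $Z$.
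\end{enumerate}
\end{lemma}
\begin{proof}
Sliding dots through a braid $\beta$ with the homotopies $\xi$ shows that the equivalence $\beta$ carries $\ell_j$ to $\ell_{\beta(j)}$ up to homotopy. So we may assume that $Q=P_2$ and $j=2$.

For any $Y$, let $UY$ be the result of attaching a cap and a cup to the ends $1,2$. Then $UY\in\gen Q$. By neck cutting, the composition of the two saddles $Y\to UY\to Y$ is $x_1+x_2=H-\ell_2$. Hence $H=\ell_2$ on every object of the Verdier quotient $\cD/\gen Q$. Objects of $Q^\perp$ are orthogonal to $\gen Q$ on both sides, so morphisms to and from them are the same in $\cD$ and in the quotient. This proves (1).

In (2), $H$ vanishes on $Z$ in the quotient, so there $K(Z)$ is a sum of two shifts of $Z$. An indecomposable summand $Y\in Q^\perp$ of $K(Z)$ is a summand of this sum in the quotient, and therefore also in $\cD$. So $Z$ is a shift of $Y$, and (1) applies.
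\end{proof}

The cone of $H$ forgets the local system of a curve that is not confined.

\begin{lemma}\label{forget}
Let $(\gamma,V)$ and $(\gamma,V')$ be indecomposable objects on the same bigraded closed curve, which is not confined. If $K(\gamma,V)$ is a sum of objects on confined closed curves, then
\[
K(\gamma,V)^{\oplus\dim V'}\cong K(\gamma,V')^{\oplus\dim V}.
\]
\end{lemma}
\begin{proof}
Call the two sides $M$ and $M'$. Let $Y=(\delta,W)$ be indecomposable, with $\delta$ a confined closed curve. All summands of $K(Y)$ are confined, so none lies on $\gamma$. For every $Z$, both $\Hom^*(Y,K(Z))$ and $\Hom^*(K(Y),Z)$ are, up to a fixed shift, the homology of the cone of $H$ on $\hom(Y,Z)$. Theorem \ref{known}(2) now gives
\[
\dim\Hom^*(Y,M)=\dim\Hom^*(Y,M').
\]
Apply theorem \ref{known}(2) to both sides of this equation. Taking $W$ with a generic eigenvalue shows that the terms proportional to $\dim W$ agree. Hence the additional terms agree for every $W$. A local system is determined by the dimensions of the spaces of morphisms from all Jordan blocks $W$. So $M$ and $M'$ have the same summands on $\delta$, with the same bigradings and multiplicities.

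This holds for all $\delta$, so $M$ is a summand of $M'$. Their minimal complexes have the same number of generators, so $M\cong M'$.
\end{proof}

Next we extract the winding numbers from the Euler characteristic
\[
\chi(Y)\in\Z[q^{\pm1}][P_2]\oplus\Z[q^{\pm1}][P_4].
\]

\begin{lemma}\label{euler}
Let $Z=(\gamma,V)$ and let $\{i,i',j\}=\{2,3,4\}$.
\begin{enumerate}
\item If $Z\in\gen Q$ with $Q$ of connectivity $j$, then $w_j=0$.
\item If $Z\in Q^\perp$ with $Q$ of connectivity $j$, then $w_i=w_{i'}$.
\item Suppose that every indecomposable summand of $K(Z)$ lies on a null-homologous closed curve and belongs to $Q^\perp$ for some $Q$ of connectivity $j$. Then $w_i=w_{i'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Along $\gamma$ the pieces $D^n$ and $S^n$ alternate, and each changes the parity of the homological degree. So the generators are paired up by the pieces $D^n$. Each pair contributes $\epsilon(q^a-q^{a+2n})\dim V$ to the coefficient of its vertex, for some $a$ and with a sign $\epsilon$ that is the same for all pairs. This gives
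\begin{equation}\label{expansion}
\chi(Z)\equiv\pm2\dim V\,(q-1)\,\omega \pmod{(q-1)^2},\qquad \omega=w_4[P_2]+w_2[P_4].
\end{equation}

At $q=1$ a crossing change only changes the sign of $\chi$. So for a rational tangle $Q$ of connectivity $j$, the value of $\chi\br Q$ at $q=1$ is $\pm c_j$, where
\[
c_2=[P_2],\qquad c_3=[P_2]-[P_4],\qquad c_4=[P_4].
\]
In case (1), $\chi(Z)$ is a multiple of $\chi\br Q$, so $\omega$ is proportional to $c_j$. By \eqref{sumzero} this means $w_j=0$.

The graded Euler characteristic of $\hom(Y,Y')\otimes_{k[t]}k$ depends only on $\chi(Y)$ and $\chi(Y')$, and it is $\Z[q^{\pm1}]$-linear in the latter. At $q=1$ it is the bilinear form with matrix $\left(\begin{smallmatrix}4&2\\2&4\end{smallmatrix}\right)$. By \eqref{sumzero},
\[
(c_2,\omega)=2(w_4-w_3),\qquad (c_3,\omega)=2(w_4-w_2),\qquad (c_4,\omega)=2(w_2-w_3).
\]
So in (2) and (3) we must show that $(c_j,\omega)=0$. If $Y\in Q^\perp$ and $\chi(Y)=(q-1)^r\psi$, then $\chi\br Q$ pairs to zero with $\psi$, and hence $(c_j,\psi(1))=0$. With $r=1$ this proves (2).

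In case (3), formula \eqref{expansion} allows us to take $r=2$ for every summand of $K(Z)$. Adding up, we get $\chi(K(Z))=(q-1)^2\psi$ with $(c_j,\psi(1))=0$. On the other hand $\chi(K(Z))$ is a unit times $(q^2-1)\chi(Z)$. So $\psi(1)$ is a nonzero scalar times $\omega$.
\end{proof}

\subsection{Curves shared by two tangles}

\begin{definition}
Let $T$ be a tangle of connectivity $i$. An object $Y\in\cD$ is \emph{modelled on $T$} if $\ell_i\simeq0$ on $Y$ and every indecomposable summand of $K(Y)$ is a summand of $K\br T$.
\end{definition}

This property passes to summands, and $\br T$ has it by proposition \ref{gauge}. So does the cone $Y_n$ of $H^n$ on $\br T$, for $n\ge1$. Indeed, the homotopy $h$ commutes with $H$, and $K(Y_n)$ is the cone of $H^n$ on $K\br T$, where $H\simeq0$.

\begin{theorem}\label{shared}
Let $T,T'$ be tangles of different connectivities $i,i'$ and let $j$ be the third index. Suppose that indecomposable objects $Z$ and $Z'$ lie on the same closed curve $\gamma$ and are modelled on $T$ and $T'$ respectively. Then
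\[
w_i=w_{i'}\quad\text{and}\quad w_j=-2w_i .
\]
Moreover, $\theta Z'$ is modelled on $T'$ for every $\theta\in G$.
\end{theorem}
\begin{proof}
If $\gamma$ is null-homologous then $\theta Z'\cong Z'$ and there is nothing to prove, so assume it is not. We give $Z$ and $Z'$ the same bigrading. By \eqref{sumzero}, and because $\theta$ only rescales $\ell_{i'}$, it suffices to show that $w_i=w_{i'}$ and $K(\theta Z')\cong K(Z')$. We start with two observations.

(A) \emph{Neither $Z$ nor $Z'$ belongs to any $\gen Q$.} Otherwise both do. Then $K(Z)$ and $K(Z')$ are nonzero objects of $\gen Q$, and by theorem \ref{connectivity} both $T$ and $T'$ have the connectivity of $Q$.

(B) \emph{If $Q$ has connectivity $i$, then $K(Z)$ has no nonzero summand in $Q^\perp$, and likewise for $i'$ and $Z'$.} Otherwise $H\simeq0$ on $Z$ by lemma \ref{orthogonal}. Then $Z$ is a summand of $K(Z)$ and hence of $K\br T$. It is not rational by (A), and it is not special because $\gamma$ is not null-homologous. This contradicts theorem \ref{known}(4).

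Now we distinguish two cases.
\begin{itemize}
\item \emph{The curve $\gamma$ is not confined.} By theorem \ref{known}(4), lemma \ref{forget} applies. It shows that $K(\theta Z')\cong K(Z')$, and that $K(Z)$ and $K(Z')$ have the same indecomposable summands. These are summands of both $K\br T$ and $K\br{T'}$, so by theorem \ref{connectivity} none of them is rational. Each is therefore special for some $Q$, and by (B) this $Q$ has connectivity $j$. Lemma \ref{euler}(3) gives $w_i=w_{i'}$.

\item \emph{The curve $\gamma$ is confined.} By (A) and (B), all objects on $\gamma$ belong to $Q^\perp$ for some $Q$ of connectivity $j$. Lemma \ref{euler}(2) gives $w_i=w_{i'}$. On $Q^\perp$ the cone of $H$ is the cone of $\ell_j$, by lemma \ref{orthogonal}(1). Hence $K(\theta Z')\cong\theta K(Z')$. The summands of $K(Z')$ belong to $Q^\perp$ and are special or rational. A rational one has one vanishing winding number and two equal ones by lemma \ref{euler}, so by \eqref{sumzero} all three vanish. Thus all summands lie on null-homologous curves, and $\theta K(Z')\cong K(Z')$.\qedhere
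\end{itemize}
\end{proof}

\subsection{Positive mutation}

\begin{lemma}\label{criterion}
Let $T,T'$ be tangles and $\theta\in G$. Suppose that $\theta Z\cong Z$ for every indecomposable summand $Z$ of $\br T$ that lies on the same closed curve as an object modelled on $T'$. Then
\begin{enumerate}
\item $\dim\Hom^*(Y,\theta\br T)=\dim\Hom^*(Y,\br T)$ for every $Y$ modelled on $T'$,
\item $\hom(\br{T'},\theta\br T)\simeq\hom(\br{T'},\br T)$ as bigraded complexes over $k[H]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z$ be an indecomposable summand of $\br T$. If it is an arc, or if its curve carries a summand of $Y$, then $\theta Z\cong Z$. Otherwise $Z$ and $\theta Z$ contribute the same Poincar\'e series by theorem \ref{known}(2). This proves (1).

Apply (1) to the cones of $H^n$ on $\br{T'}$. We find that the Poincar\'e polynomial $p_n$ of the homology of $C/H^n$ is the same for both complexes $C$ in (2). It remains to see that the $p_n$ determine $C$.

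Up to homotopy, $C$ is a sum of shifts of $k[H]$ and of the complexes $k[H]\xrightarrow{H^m}k[H]$ with $m\ge1$. Let $F$ be the polynomial that records the bidegrees of the former, and let $M_m$ record the bidegrees of the targets of the latter. Put $z=q^{-2}$ and $p_0=0$. Then
\[
(1-z)p_n=F(1-z^n)+\sum_mM_m\bigl(1-z^{\min(m,n)}\bigr)\bigl(1+s^{-1}z^{\max(m,n)}\bigr).
\]
For $b_n=z^{-n}(p_{n+1}-p_n)$ this yields $b_{n-1}-b_n=(1+s^{-1})M_n$. So we recover all $M_n$, and then $F$.
\end{proof}

Consider an oriented link $L=(T',T)$. The four ends lie on a single component exactly when the connectivities $i$ of $T$ and $i'$ of $T'$ are different. This always holds for a knot. If $L$ enters the ball at the end $1$, then it leaves at $i$ and $i'$ and enters at the remaining end $j$. So $\rho_j$ is the half turn that respects the orientation, and $(T',\rho_jT)$ is the \emph{positive mutant} of $L$.

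\begin{theorem}\label{positive}
Let $L=(T',T)$ be a knot, or a link in which the four ends lie on one component, and let $L^+$ be its positive mutant. Then $C(L^+)\simeq C(L)$ as bigraded complexes over $k[H]$.
\end{theorem}
\begin{proof}
If a summand of $\br T$ lies on the same closed curve as an object modelled on $T'$, then $w_j$ is even by theorem \ref{shared}. By lemma \ref{signs} the summand is fixed by $\rho_j$. So lemma \ref{criterion} applies with $\theta=\rho_j$. The signs of the crossings do not change, so the shift in \eqref{gluing} is the same for both links.
\end{proof}

\subsection{Algebraic tangles}

The sum $T_1+T_2$ is obtained by joining the eastern ends of $T_1$ to the western ends of $T_2$. The \emph{algebraic tangles} form the smallest class that contains the rational tangles and is closed under sums, braid moves and the half turns $\rho_j$. Braid moves and half turns generate all orientation preserving mapping classes of $\Sigma$, so sums in other directions are included.

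\begin{definition}
A tangle $T$ is \emph{balanced} if every closed curve that carries both a summand of $\br T$ and an object modelled on a tangle of different connectivity is null-homologous.
\end{definition}

Juxtaposition also defines an operation $Y_1+Y_2$ on $\cD$, with $\br{T_1+T_2}=\br{T_1}+\br{T_2}$. Let $T^\vee$ be the mirror image of $T$ in the plane that separates east from west. Moving a tangle from one side of a closed diagram to the other gives, up to a fixed shift,
\begin{equation}\label{adjunction}
\Hom^*(Y,Y_1+\br T)\cong\Hom^*(Y+\br{T^\vee},Y_1).
\end{equation}

\begin{lemma}\label{sums}
Write $\theta_\mu=(1,1,\mu)\in G$.
\begin{enumerate}
\item $\theta_\mu(Y_1+Y_2)\cong\theta_\mu Y_1+\theta_\mu Y_2$ and $\rho_2(Y_1+Y_2)\cong\rho_2Y_2+\rho_2Y_1$.
\item If $Y$ is modelled on $T'$, then $Y+\br T$ is modelled on $T'+T$.
\end{enumerate}
\end{lemma}
\begin{proof}
The statement on $\rho_2$ holds because $\rho_2$ exchanges east and west. For $\theta_\mu$, let $f_1,f_2$ be paths in $B$. If both are endomorphisms of $P_2$, their juxtaposition is their product in $\End(P_2)$, which is respected by $\theta_\mu$. Otherwise the juxtaposition is a morphism to or from copies of $P_4$. Such a morphism is fixed by $\theta_\mu$ and killed by $\ell_4$. Since $\ell_4=x_1-x_4=x_2-x_3$ can be evaluated on either factor, the juxtaposition is zero unless both $f_1$ and $f_2$ are fixed by $\theta_\mu$. This proves (1).

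For (2), note that $K(Y+\br T)=K(Y)+\br T$. This gives the condition on summands. If $T'$ or $T$ has connectivity $4$, then so has $T'+T$, and $\ell_4$ is null-homotopic because it is so on one factor. In the other cases we use
\[
\ell_2=x_1-x_2=x_4-x_3,\qquad \ell_3=x_1+x_3=x_4+x_2 .
\]
So for $i=2,3$, the condition $\ell_i\simeq0$ says that each western dot is homotopic to $(-1)^i$ times the eastern dot on the same strand. These homotopies can be concatenated.
\end{proof}

\begin{proposition}\label{balanced}
Every algebraic tangle without closed components is balanced.
\end{proposition}
\begin{proof}
The complex of a rational tangle is an arc, so rational tangles are balanced. Half turns change neither the curves nor the connectivity of a tangle, so they preserve the property. Braid moves preserve it too, by theorem \ref{known}(3) and because $\beta$ takes objects modelled on $T'$ to objects modelled on $\beta T'$. It remains to treat $T=T_1+T_2$, where $T_1$ and $T_2$ are balanced. They do not both have connectivity $4$, since that would create a closed component.

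Suppose that a summand of $\br T$ and an indecomposable $Z'$ lie on the same closed curve, and that $Z'$ is modelled on a tangle $T'$ whose connectivity differs from that of $T$. Assume that the curve is not null-homologous. By theorem \ref{shared} all three winding numbers are nonzero, and every $\theta Z'$ is modelled on $T'$. Put
\[
\Phi(\lambda,\mu_1,\mu_2)=\dim\Hom^*\bigl(\theta_\lambda Z',\ \theta_{\mu_1}\br{T_1}+\theta_{\mu_2}\br{T_2}\bigr).
\]
This function has three properties.
\begin{itemize}
\item It does not change if all three arguments are multiplied by the same scalar, by lemma \ref{sums}(1).
\item $\Phi(\lambda,\mu,1)$ does not depend on $\mu$. By \eqref{adjunction} and lemma \ref{sums}(2) it equals $\dim\Hom^*(Y,\theta_\mu\br{T_1})$ with $Y$ modelled on $T'+T_2^\vee$. By lemma \ref{criterion}(1) it is enough to check that $T'+T_2^\vee$ and $T_1$ have different connectivities. If $T_2$ has connectivity $4$, then $T'+T_2^\vee$ has connectivity $4$ and $T_1$ does not. Otherwise adding $T_2^\vee$ permutes the three connectivities and takes that of $T$ to that of $T_1$.
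\item $\Phi(\lambda,1,\mu)$ does not depend on $\mu$. This is the previous argument applied to $\rho_2T=\rho_2T_2+\rho_2T_1$ and $\rho_2Z'$.
\end{itemize}
Together these give
\[
\Phi(\lambda,1,1)=\Phi(\lambda,\lambda,1)=\Phi(1,1,\lambda^{-1})=\Phi(1,1,1).
\]
But $w_4\ne0$, so the eigenvalue of the monodromy of $\theta_\lambda Z'$ runs through all of $k^\times$. Since $\br T$ has a summand on the same curve, the additional term in theorem \ref{known}(2) is nonzero for some $\lambda$ and zero for generic $\lambda$. This is a contradiction.
\end{proof}

\begin{theorem}\label{algebraic}
Let $L=(T',T)$ be a knot, or a link in which the four ends lie on one component. If $T$ is algebraic and has no closed components, then all three mutants $L_j=(T',\rho_jT)$ satisfy $C(L_j)\simeq C(L)$ as bigraded complexes over $k[H]$.
\end{theorem}
\begin{proof}
By proposition \ref{balanced}, lemma \ref{criterion} applies to every $\theta\in G$, and in particular to $\rho_j$. We orient $L_j$ like $L$ outside the ball. The two strands of $T$ then either both keep their orientation or are both reversed, so the signs of the crossings do not change.
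\end{proof}

\begin{corollary}\label{allfields}
Suppose that two knots differ by a positive mutation, or by any mutation of an algebraic tangle. Then over every field they have isomorphic bigraded Khovanov homology and isomorphic Bar-Natan homology. In each bidegree their integral Khovanov homology groups have the same rank and, for every prime $p$, the same number of cyclic summands of $p$-power order.
\end{corollary}
\begin{proof}
In characteristic $2$ the first statement is known \cite{Bl,W2,KWZ1}. In the other characteristics, apply theorems \ref{positive} and \ref{algebraic} and take the homology of $C/H^2$ and of $C$. The second statement follows from the universal coefficient theorem.
\end{proof}

\begin{remark}
The two non-positive mutants of a knot are positive mutants of each other. So among the four knots obtained from any Conway sphere, at most two Khovanov homologies occur over a given field. By theorem \ref{shared} and lemma \ref{criterion}, these can only differ if $\br T$ contains a closed curve with winding numbers $(w,w,-2w)$ and $w$ odd. We do not know whether any tangle has such a curve.
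\end{remark}

\end{document}
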